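\documentclass[draftcls,onecolumn]{IEEEtran}
\usepackage{amsmath,amssymb,amsthm,algorithm,algorithmic}
\newcommand{\C}{\mathbb{C}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cCN}{\mathcal{CN}}
\newcommand{\tH}{\mathrm{H}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\re}{Re}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\theoremstyle{definition}
\newtheorem{definition}{Definition}

\begin{document}

\title{How Good Are Gabor Frames? A Sharp Restricted Isometry Bound and Its Role in Model Selection}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
A Gabor frame in $\C^n$ consists of the $n^2$ time--frequency shifts of one seed vector. This paper asks how many nonzero entries such a frame can tolerate when every support and every choice of nonzero values must be recovered. For a random seed, the best previous guarantee known to us is of order $n/\log^4 n$. We prove that the restricted isometry property holds up to order $n/\log^2 n$ over every finite abelian group. We also prove that this order cannot be improved in general: over $\Z_2^d$ the property fails at a constant multiple of $n/\log^2 n$, so these frames are strictly worse than matrices with independent entries. The upper bound follows from a deviation inequality that holds for an arbitrary family of contractions applied to one random vector. It yields exact model selection for every support, at the optimal signal strength and with no condition on the dynamic range of the signal. The same method shows that $O(k\log(\mathrm{e}n/k))$ random samples of a Gaussian convolution suffice for stable recovery of all $k$-sparse signals up to $k\asymp n/\log^3 n$. This optimal count was previously known only for $k\lesssim\sqrt{n/\log n}$.
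\end{abstract}

\section{Introduction}
\subsection{Background}
Consider the linear model $y=X\beta+\eta$, in which $\beta\in\C^p$ has at most $k$ nonzero entries and $\eta$ is noise. In radar and channel identification the design matrix $X$ cannot be chosen freely. One transmits a single waveform and receives a sparse combination of its delayed and modulated copies, so the columns of $X$ form a Gabor frame.

Let $G$ be an abelian group of order $n\ge2$. For $a\in G$ and a character $\chi$ of $G$, put $(T_af)(t)=f(t-a)$ and $(W_\chi f)(t)=\chi(t)f(t)$. The \emph{Gabor frame} with seed $g\in\C^G$ is the $n\times n^2$ matrix $X$ with columns $n^{-1/2}W_\chi T_ag$. The classical case is $G=\Z_n$.

Bajwa, Calderbank, and Jafarpour \cite{bcj} showed that one step of thresholding with an Alltop Gabor frame finds the support of $\beta$ for $k$ up to order $n/\log n$. Their guarantee needs a random support, and it weakens when the nonzero entries have unequal magnitudes. Removing these restrictions leads to three questions:
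\begin{itemize}
\item[] \textbf{[Recovery]} For which $k$ can \emph{every} $k$-sparse signal be recovered stably?
\item[] \textbf{[Model Selection]} At what signal strength can every support be found efficiently?
\item[] \textbf{[Cost of Structure]} Is anything lost in comparison with a matrix of independent entries?
\end{itemize}
The standard tool for these questions is the \emph{restricted isometry constant} $\delta_k(X)$, the least $\delta$ such that $\big|\|X\beta\|_2^2-\|\beta\|_2^2\big|\le\delta\|\beta\|_2^2$ for all $k$-sparse $\beta$. An $n\times n^2$ Gaussian matrix has small $\delta_k$ up to $k\asymp n/\log n$, and no matrix of that size does better \cite{fr}.

\subsection{Main Contributions}
\textbf{Restricted Isometry:} We prove that a Gabor frame with a random seed satisfies $\delta_k\le\delta$ whenever $n\ge C\delta^{-2}k\log^2n$ (Theorem~\ref{thm:gabor}). This is a special case of a general inequality (Theorem~\ref{thm:main}). For any $m\times n$ matrices $V_1,\dots,V_p$ of spectral norm at most one, with high probability
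\[
\sup_{\|\beta\|_1\le1}\bigg|\Big\|\sum_i\beta_iV_ig\Big\|_2-\Big\|\sum_i\beta_iV_i\Big\|_F\bigg|\le C\sqrt{\log(2m)\log(2p)}.
\]

\textbf{Sharpness:} For $G=\Z_2^d$ and a Gaussian seed, the restricted isometry property fails at $k\asymp n/\log^2n$, and basis pursuit fails at $k\asymp n\log\log n/\log^2n$ (Theorem~\ref{thm:lower}). Both logarithms above are therefore necessary.

\textbf{Model Selection and Recovery:} Iterated thresholding identifies every support of size up to $cn/\log^2n$ at the optimal signal strength (Theorem~\ref{thm:ms}). For channels with delays but no modulations, we obtain the optimal number of samples, with no extra logarithm, up to sparsity $cn/\log^3n$ (Theorem~\ref{thm:conv}).

\subsection{Relationship to Previous Work}
Coherence bounds give recovery of all signals only up to $k\asymp\sqrt n$ \cite{prt08,hs}. With a random seed, one fixed signal can be recovered up to $k\asymp n/\log n$ \cite{pr}. For the restricted isometry property, Pfander, Rauhut, and Tropp \cite{prt13} reached $k\asymp n^{2/3}$ up to logarithms. Krahmer, Mendelson, and Rauhut \cite{kmr} then proved that $n\gtrsim\delta^{-2}k\log^2k\log^2n$ suffices, and to our knowledge this has remained the best bound. Recent explicit constructions of restricted isometries \cite{km} are not Gabor frames.

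For $m$ rows of a random circulant matrix, \cite{kmr} requires $m\gtrsim k\log^2k\log^2n$, which was improved to $k\log^2k\log n$ in \cite{hpx}. Mendelson, Rauhut, and Ward \cite{mrw} proved stable recovery from $m\gtrsim k\log(\mathrm{e}n/k)$ random rows when $k\lesssim\sqrt{n/\log n}$. For larger $k$ their bound has additional logarithmic factors.

The closest parallel is the theory of subsampled orthonormal matrices. Haviv and Regev \cite{hr} treated each range of magnitudes with its own approximation. B{\l}asiok et al.\ \cite{bllmr} used subspaces of $\Z_2^d$ to prove a lower bound for Walsh matrices, and Burstein, Iosevich, and Krause \cite{bik} recently matched it by an entropic descent argument. In that setting each measurement is a scalar with its own randomness. Here the measurements share one random vector, and the operators do not commute.

Our proof borrows several ideas. It uses Maurey's sampling method \cite{pisier} and the separation of scales of \cite{hr}. It charges all scales to one telescoping entropy budget, in the spirit of \cite{vh,bik}. It replaces union bounds by changes of measure, combined with truncation, as in \cite{oliveira,cg}. The new step is to turn coarse approximations of an operator into an \emph{exact} orthogonal decomposition of its output space, so that errors from different scales add in squares. Theorem~\ref{thm:conv} also uses the small-ball method \cite{kmend,mrw}.

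\subsection{Notation}
We write $\|A\|$, $\|A\|_F$, and $A^\tH$ for the spectral norm, the Frobenius norm, and the conjugate transpose. Relative entropy is denoted by $D(\nu\|\pi)$, and logarithms are natural unless a base is shown. The letters $C$ and $c$ denote positive constants that may change from line to line. They depend only on the constant $K$ of Definition~\ref{def:adm}.

\subsection{Organization}
Section~\ref{sec:rip} states the deviation inequality and the restricted isometry bounds. Section~\ref{sec:rec} treats model selection and recovery, and Section~\ref{sec:lower} proves sharpness. The remaining proofs are in Section~\ref{sec:proofs}, and Section~\ref{sec:conc} discusses limitations. Standard facts are collected in the Appendix.

\section{Restricted Isometries from a Single Random Vector}\label{sec:rip}
\subsection{Assumptions}
We need only one property of the seed.
\begin{definition}[Admissible Seed]\label{def:adm}
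A random vector $g\in\C^n$ is \emph{admissible} with constant $K\ge1$ if every Hermitian $Q$ with $\|Q\|\le1/K$ satisfies
\[
\E\exp(g^\tH Qg-\tr Q)\le\exp(K\|Q\|_F^2).
\]
\end{definition}
This is the exponential-moment form of the Hanson--Wright inequality \cite{rv}. It holds for $g\sim\cCN(0,I)$ and for vectors of independent real sub-Gaussian entries with mean zero and variance one. It also holds for independent uniform phases: multiply them by independent random signs and condition on the phases.

\subsection{Main Results}
\begin{theorem}[Deviation Inequality]\label{thm:main}
Let $V_1,\dots,V_p\in\C^{m\times n}$ satisfy $\|V_i\|\le1$, and write $H_\beta=\sum_i\beta_iV_i$. Let $g$ be admissible and let $u\ge1$. With probability at least $1-\mathrm{e}^{-u}$, every $\beta\in\C^p$ satisfies
\[
\big|\|H_\beta g\|_2-\|H_\beta\|_F\big|\le C\|\beta\|_1\sqrt{\log(2m)\log(2p)+u}.
\]
\end{theorem}

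\begin{theorem}[Gabor Frames and Circulant Matrices]\label{thm:gabor}
Let $g\in\C^G$ be admissible, $0<\delta<1$, and $u\ge1$. Each of the following holds with probability at least $1-\mathrm{e}^{-u}$.
\begin{enumerate}
\item The Gabor frame with seed $g$ has $\delta_k\le\delta$, provided $n\ge C\delta^{-2}k(\log^2n+u)$.
\item For a fixed set $\Omega\subset G$ of size $m$, the map $\beta\mapsto m^{-1/2}(\beta*g)|_\Omega$ has $\delta_k\le\delta$, provided $m\ge C\delta^{-2}k(\log(2m)\log n+u)$.
\end{enumerate}
\end{theorem}
\begin{proof}
The $n^2$ unitary matrices $W_\chi T_a$ are orthogonal in the Frobenius inner product. Taking them as the $V_i$ gives $\|H_\beta\|_F=\sqrt n\|\beta\|_2$ and $X\beta=n^{-1/2}H_\beta g$. Now apply Theorem~\ref{thm:main} with $\|\beta\|_1\le\sqrt k\|\beta\|_2$. For the second claim, take the shifts $T_a$ restricted to the rows in $\Omega$. Then $\|H_\beta\|_F=\sqrt m\|\beta\|_2$.
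\end{proof}

\subsection{Discussion}
The first claim removes the factor $\log^2k$ from the bound of \cite{kmr} and keeps the dependence $\delta^{-2}$. One may take $u=\log^2n$ at the cost of a constant. The proof uses no group structure, so the claim holds for the orbit of $g$ under any $n^2$ unitary matrices that are orthogonal in the Frobenius inner product.

For a Gaussian matrix with independent entries, the analogue of Theorem~\ref{thm:main} has $\log(2p)$ in place of $\log(2m)\log(2p)$. Thus reusing one random vector costs at most a factor $\log(2m)$ in the number of measurements, whatever the operators are. Section~\ref{sec:lower} shows that this cost can be incurred.

\section{Model Selection and Recovery of Sparse Signals}\label{sec:rec}
\subsection{Exact Model Selection}
Algorithm~\ref{alg} repeats the thresholding step of \cite{bcj} on the residual. It does not use $k$, and each iteration takes $O(n^2\log n)$ operations. Such schemes are well known \cite{bd,ndaoud}, and what is new below is the range of $k$. We include the short analysis for completeness.

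\begin{algorithm}[t]
\caption{Iterated Thresholding for Model Selection}\label{alg}
\textbf{Input:} The matrix $X$, the vector $y$, and a threshold $\lambda>0$\\
\textbf{Output:} An estimate $\widehat\cS$ of the support
\begin{algorithmic}
\STATE $b\leftarrow0$, \quad $L\leftarrow\lceil\log_2\max\{\|y\|_2/\lambda,1\}\rceil+\lceil\log_2p\rceil+2$
\FOR{$t=0,\dots,L$}
\STATE $\lambda_t\leftarrow\max\{2^{-t}\|y\|_2,\lambda\}$
\STATE $b\leftarrow b+X^\tH(y-Xb)$, then set to zero all entries with $|b_i|\le\lambda_t$
\ENDFOR
\STATE $\widehat\cS\leftarrow\{i:b_i\ne0\}$
\end{algorithmic}
\end{algorithm}

\begin{theorem}[Model Selection for Every Support]\label{thm:ms}
With probability at least $1-\mathrm{e}^{-\log^2n}$, a Gabor frame with an admissible seed has the following property. Let $\beta$ have any support $\cS$ with $1\le|\cS|\le cn/\log^2n$, let $\eta\sim\cCN(0,\sigma^2I)$, and suppose that
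\[
\min_{i\in\cS}|\beta_i|\ge10\sigma\sqrt{\log p},\qquad p=n^2.
\]
Then Algorithm~\ref{alg} with $\lambda=4\sigma\sqrt{\log p}$ returns $\cS$ with probability at least $1-p^{-1}$ over the noise.
\end{theorem}
A signal strength of order $\sigma\sqrt{\log p}$ is needed even to locate a single nonzero entry. In contrast to \cite{bcj}, the support is arbitrary and the ratio between the largest and smallest nonzero entries plays no role. The price is a random seed and one logarithm in $k$.

\subsection{The Optimal Number of Samples for Convolutions}
If the channel has delays only, then the output is $\beta*g$, and it suffices to observe a few of its entries.
\begin{theorem}[Subsampled Convolutions]\label{thm:conv}
Let $g\sim\cCN(0,I)$ on $G$, and let $t_1,\dots,t_m$ be independent and uniform in $G$. Define $(X\beta)_l=m^{-1/2}(\beta*g)(t_l)$. Suppose that
\[
1\le k\le cn/\log^3n\qquad\text{and}\qquad m\ge Ck\log(\mathrm{e}n/k).
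\]
Then, with probability at least $0.99$, we have $\|X\beta\|_2\ge\|\beta\|_2/20$ for all $\beta$ with $\|\beta\|_1\le2\sqrt k\|\beta\|_2$.
\end{theorem}
To see what this gives, let $\beta$ be $k$-sparse and $\|\eta\|_2\le\varepsilon$. Let $\widehat\beta$ minimize the $\ell_1$-norm subject to $\|y-X\widehat\beta\|_2\le\varepsilon$. The error $h=\widehat\beta-\beta$ obeys $\|h\|_1\le2\|h_\cS\|_1\le2\sqrt k\|h\|_2$, so $\|h\|_2\le40\varepsilon$. Uniform recovery by basis pursuit requires $m\gtrsim k\log(\mathrm{e}n/k)$ for any matrix \cite[Ch.~10]{fr}. The number of samples is therefore optimal up to a constant.

\section{Why Two Logarithms?}\label{sec:lower}
The group $\Z_2^d$ carries about $2^{d^2/2}$ quadratic phase functions, and each is a common eigenvector of many time--frequency shifts. This is enough for a random seed to be atypical for one of them.

\begin{theorem}[Nearly Annihilated Sparse Signals]\label{thm:lower}
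Let $G=\Z_2^d$, $n=2^d$, and $g\sim\cCN(0,I)$. Let $\tau\in(0,1/2]$ and let $r$ be a power of two, both possibly depending on $d$, with $r\log_2(2/\tau)\le d^2/10$. With probability tending to one as $d\to\infty$, there is a vector $\beta$ with $k=n/r$ nonzero entries, each equal to $\pm k^{-1/2}$, such that the Gabor frame satisfies $\|X\beta\|_2^2\le\tau$.
\end{theorem}
\begin{proof}
Write $k=2^j$, so that $j\ge d-2\log_2d$. Write points of $G$ as $(b,s)$ with $b\in\Z_2^{d-j}$ and $s\in\Z_2^j$. For a quadratic form $q(s)=\sum_{i<l}q_{il}s_is_l$, let $M_q$ denote multiplication by $(-1)^{q(s)}$. Since $q(s)+q(s+a)$ is affine in $s$, the operator $M_qT_{(0,a)}M_q$ equals $\pm W_\chi T_{(0,a)}$ for some character $\chi$. Hence there is a vector $\beta$ of the required form with
\[
X\beta=\frac1{\sqrt{nk}}\sum_{a\in\Z_2^j}M_qT_{(0,a)}M_q\,g .
\]
Summing over $a$ gives
\[
\|X\beta\|_2^2=\frac1r\sum_b|z_{q,b}|^2,\qquad z_{q,b}=\frac1{\sqrt k}\sum_s(-1)^{q(s)}g(b,s).
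\]
It suffices to find $q$ for which the event $\mathcal A_q=\{|z_{q,b}|^2\le\tau\text{ for all }b\}$ occurs.

At most $2^{j^2/4}$ binary $j\times j$ matrices have rank at most $j/8$. For large $d$, a greedy choice therefore gives a family $\mathcal Q$ of at least $2^{j(j-1)/2-j^2/4}\ge2^{d^2/5}$ forms whose associated alternating matrices have pairwise differences of rank greater than $j/8$. A quadratic form whose alternating matrix has rank $\rho$ has bias at most $2^{-\rho/2}$. So, for distinct $q,q'\in\mathcal Q$, the standard complex Gaussians $z_{q,b}$ and $z_{q',b}$ have a real correlation of modulus at most $\theta=2^{-j/16}$.

Variables with different $b$ are independent. Thus
\[
P=\Pr(\mathcal A_q)=(1-\mathrm{e}^{-\tau})^r\ge(\tau/2)^r\ge2^{-d^2/10}.
\]
On the set $|z|^2,|z'|^2\le\tau$, the joint density of $(z_{q,b},z_{q',b})$ is at most the product of its marginals times
\[
(1-\theta^2)^{-1}\exp\big(2\theta\tau/(1-\theta^2)\big)\le\mathrm{e}^{2\theta}.
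\]
Hence $\Pr(\mathcal A_q\cap\mathcal A_{q'})\le\mathrm{e}^{2r\theta}P^2$. By Chebyshev's inequality, the probability that no $\mathcal A_q$ occurs is at most $(|\mathcal Q|P)^{-1}+\mathrm{e}^{2r\theta}-1$, which tends to zero.
\end{proof}

Take $\tau$ fixed and $r\asymp d^2$. Then, for every fixed $\delta<1$, we have $\delta_k\ge\delta$ once $k$ exceeds a constant multiple of $n/\log^2n$, the constant depending on $\delta$. Together with Theorem~\ref{thm:gabor}, this identifies $n/\log^2n$ as the exact order of the restricted isometry threshold over $\Z_2^d$. It also shows that Theorem~\ref{thm:main} is sharp for $m=n$ and $p=n^2$.

Next take $\tau=1/(4r)$ and $r\asymp d^2/\log d$. A Gabor frame is tight, with $XX^\tH=\|g\|_2^2I$. So $\beta'=X^\tH X\beta/\|g\|_2^2$ satisfies $X\beta'=X\beta$. On the likely event $\|g\|_2^2\ge n/2$,
\[
\|\beta'\|_1\le n\|\beta'\|_2=\frac{n\|X\beta\|_2}{\|g\|_2}\le\sqrt{2n\tau}<\sqrt k=\|\beta\|_1 .
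\]
Basis pursuit therefore fails at $k\asymp n\log\log n/\log^2n$, even without noise.

\section{Proofs of Main Results}\label{sec:proofs}
List the matrices $\pm V_i$ and $\pm\sqrt{-1}\,V_i$ as $U_1,\dots,U_{4p}$. For a probability vector $\rho$ on these indices, put $H(\rho)=\sum_\omega\rho_\omega U_\omega$. Let $\cH$ be the set of all such matrices. It contains $H_\beta$ whenever $\|\beta\|_1\le1/\sqrt2$, and its members have norm at most one. Put
\[
\cE=\log(2m)\log(2p)+u .
\]
By homogeneity, Theorem~\ref{thm:main} follows once we show that $\big|\|Hg\|_2-\|H\|_F\big|\le C\sqrt\cE$ for all $H\in\cH$.

\subsubsection{Proof of Theorem~\ref{thm:main}}
The proof has three ingredients. Lemma~\ref{lem:approx} approximates $H$ at all scales with a small total information cost. Lemma~\ref{lem:proj} uses the approximations to split the output space. Lemma~\ref{lem:trunc} represents each piece of $H$, up to a small error, as an average of bounded matrices.

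\begin{lemma}\label{lem:approx}
There is a law $\pi$ of a sequence $A_1,A_2,\dots$ in $\cH$, each term taking finitely many values, with the following property. For every $H\in\cH$ there is a law $\nu_H$ under which $\|H-A_j\|\le2^{-j}$ for all $j$, and
\[
\sum_{j\ge1}4^{-j}D_j\le C\log(2m)\log(2p).
\]
Here $D_j$ is the relative entropy of the law of $(A_1,\dots,A_j)$ under $\nu_H$ with respect to its law under $\pi$.
\end{lemma}
\begin{proof}
Let $D(\rho)\in[0,\log4p]$ be the relative entropy of $\rho$ with respect to the uniform distribution. By Proposition~\ref{prop:type} and Markov's inequality, we can choose integers $N_l\le C4^l\log(2m)$ so that the following holds for every $\rho$. The average of $N_l$ matrices $U_\omega$, drawn independently from $\rho$, is within $2^{-l-1}$ of $H(\rho)$ with probability at least $1/2$.

We first define $\pi$. Put $A_0=0$. Given $A_{l-1}$, let $\pi_l$ minimize $D$ on the nonempty compact convex set
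\[
\mathcal C_l=\{\rho:\|H(\rho)-A_{l-1}\|\le2^{-l+2}\}.
\]
Let $A_l$ be the average of $N_l$ independent draws from $\pi_l$.

To define $\nu_H$, put $\varphi(x)=\min\{D(\rho):\|H(\rho)-H\|\le x\}$, and let $\rho_l$ attain $\varphi(2^{-l-1})$. Independently for each $l$, let $A_l$ be the average of $N_l$ independent draws from $\rho_l$, conditioned on $\|A_l-H\|\le2^{-l}$. The conditioning event has probability at least $1/2$.

Under $\nu_H$ we have $\|A_{l-1}-H\|\le2^{-l+1}$. Therefore $\rho_l\in\mathcal C_l$ and $\|H(\pi_l)-H\|\le2^{-l+3}$. Proposition~\ref{prop:ent}(a) gives
\[
D(\rho_l\|\pi_l)\le D(\rho_l)-D(\pi_l)\le\varphi(2^{-l-1})-\varphi(2^{-l+3})=:\Delta_l .
\]
The function $\varphi$ is nonincreasing with values in $[0,\log4p]$, so telescoping gives $\sum_l\Delta_l\le4\log4p$.

Passing from a sample to its average does not increase relative entropy. The chain rule and Proposition~\ref{prop:ent}(b) thus give $D_j\le\sum_{l\le j}(2N_l\Delta_l+2)$. Consequently
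\[
\sum_j4^{-j}D_j\le\frac43\sum_l4^{-l}(2N_l\Delta_l+2)\le C\log(2m)\log(2p).\qedhere
\]
\end{proof}

Let $J\ge1$ be the least integer with $4^J\ge m$. For any sequence $(A_l)$ and $j<J$, let $\mathcal W_j$ be the span, over all $l\le j$, of the left singular vectors of $A_l$ with singular value greater than $2^{-l+1}$. Put $\mathcal W_0=\{0\}$ and $\mathcal W_J=\C^m$. Let $P_j$ be the orthogonal projection onto $\mathcal W_j\cap\mathcal W_{j-1}^\perp$, and let $r_j$ be its rank. Then $\sum_{j=1}^JP_j=I$, and $P_j$ depends only on $A_1,\dots,A_j$.

\begin{lemma}\label{lem:proj}
Under $\nu_H$, we have $\|P_jH\|\le6\cdot2^{-j}$ for all $j\le J$, and $\sum_{j\le J}4^{-j}r_j\le\frac43\|H\|_F^2+1$.
\end{lemma}
\begin{proof}
The range of $P_j$ is orthogonal to $\mathcal W_{j-1}$, so $\|P_jA_{j-1}\|\le2^{-j+2}$. Adding $\|H-A_{j-1}\|\le2^{-j+1}$ gives the first claim.

For $j<J$, the rank $r_j$ is at most the number of singular values of $A_j$ above $2^{-j+1}$. By Weyl's inequality, this is at most the number of singular values of $H$ above $2^{-j}$. A singular value $\sigma$ of $H$ therefore contributes at most $\sum_{j:2^{-j}<\sigma}4^{-j}\le\frac43\sigma^2$ to the sum. Finally, $4^{-J}r_J\le4^{-J}m\le1$.
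\end{proof}

\begin{lemma}\label{lem:trunc}
Let $H=H(\rho)$, let $N=4^j$, and let $0<\epsilon\le1$. Let $P$ be an orthogonal projection of rank $r$ with $\|PH\|\le6N^{-1/2}$. Draw $\omega_1,\dots,\omega_N$ independently from $\rho$ and put
\[
M=\frac1N\sum_{a=1}^NPU_{\omega_a},\qquad F=(I+\epsilon NMM^\tH)^{-1}M .
\]
Let $F'$ be an independent copy of $F$. There is an absolute constant $C_0\ge1$ such that:
\begin{enumerate}
\item[(a)] $\|F\|^2\le1/(\epsilon N)$, whatever $P$ and the indices $\omega_a$ are;
\item[(b)] $\E\|F^\tH F'\|_F^2\le C_0^2\,r/N^2$;
\item[(c)] every matrix $Y$ with $n$ rows satisfies
\[
\|(PH-\E F)Y\|_F^2\le C_0^2\epsilon^2\Big(\|PHY\|_F^2+\frac1N\E_{\omega\sim\rho}\|PU_\omega Y\|_F^2\Big).
\]
\end{enumerate}
\end{lemma}
\begin{proof}
The singular values of $F$ have the form $\sigma/(1+\epsilon N\sigma^2)$, which gives (a).

Write $M=PH+N^{-1}\sum_aZ_a$, where the $Z_a$ are independent and centered, with $\|Z_a\|\le2$. Expand $\E[MM^\tH MM^\tH]$. A term vanishes if some index $a$ occurs in it exactly once. Among the terms with $l\le4$ factors $Z_a$ or $Z_a^\tH$, at most an absolute constant times $N^{l/2}$ survive. Each has norm at most $(6N^{-1/2})^{4-l}(2/N)^l$. Therefore
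\begin{equation}\label{eq:fourth}
\|\E(MM^\tH)^2\|\le C_0^2/N^2 .
\end{equation}

The range of $F$ lies in that of $P$, and $FF^\tH\preceq MM^\tH$. Also $(\E MM^\tH)^2\preceq\E(MM^\tH)^2$. Hence
\[
\E\|F^\tH F'\|_F^2=\tr\big[(\E FF^\tH)^2\big]\le r\|\E MM^\tH\|^2\le C_0^2\,r/N^2,
\]
which is (b).

For (c), write $M-F=SM$, where $S=\epsilon NMM^\tH(I+\epsilon NMM^\tH)^{-1}$. Since $S^2\preceq\epsilon^2N^2(MM^\tH)^2$, inequality \eqref{eq:fourth} gives $\|\E S^2\|\le C_0^2\epsilon^2$. For any $Z$ with $\|Z\|_F=1$, the Cauchy--Schwarz inequality now yields
\[
|\langle Z,(PH-\E F)Y\rangle|^2=|\E\langle SZ,MY\rangle|^2\le C_0^2\epsilon^2\,\E\|MY\|_F^2 .
\]
Splitting $MY$ into its mean and a sum of independent centered terms gives (c).
\end{proof}

\begin{proof}[Proof (Theorem~\ref{thm:main})]
We first define a good event that does not refer to $H$. Let $j\le J$, and let $\epsilon$ range over the powers of two in $[(8C_0\sqrt m)^{-1},1]$. Consider the following two families of Hermitian matrices.

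The first family is $K^{-1}U_\omega^\tH P_jU_\omega$, indexed by $(A_1,\dots,A_j,\omega)$. The second is
\[
\pm\frac{\epsilon4^j}{2K}\big(F^\tH F'+F'^{\,\tH}F\big),
\]
indexed by $(A_1,\dots,A_j)$ and two lists of $4^j$ indices. Here $F$ and $F'$ are built from $P_j$ and the two lists as in Lemma~\ref{lem:trunc}. Give $(A_1,\dots,A_j)$ the law $\pi$, and let the other indices be independent and uniform.

Every matrix $Q$ in these families has norm at most $1/K$. Proposition~\ref{prop:pac} thus applies to the variables $g^\tH Qg-\tr Q-K\|Q\|_F^2$. There are $O(\log^2(2m))$ choices of family, sign, $j$, and $\epsilon$. So its conclusion holds for all of them with probability at least $1-\mathrm{e}^{-u}$, for some $w\le C\cE$. Fix $g$ in this event.

Now let $H=H(\rho)\in\cH$ and $R=\|H\|_F$. Change the measure so that $(A_l)$ has law $\nu_H$ and all other indices are drawn independently from $\rho$. Each such index adds at most $\log4p$ to the relative entropy. Below, $\E$ refers to this measure, with $g$ fixed. The first family gives
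\[
\E\|P_jU_\omega g\|_2^2\le2\E r_j+K(D_j+\log4p+w).
\]
Lemmas~\ref{lem:approx} and~\ref{lem:proj} then imply
\begin{equation}\label{eq:var}
\sum_{j\le J}4^{-j}\,\E\|P_jU_\omega g\|_2^2\le C(R^2+\cE).
\end{equation}

Let $\bar F_j$ be the conditional mean of $F$ given $(A_l)$. The second family and Lemma~\ref{lem:trunc}(b) give
\[
\Big|\E\|\bar F_jg\|_2^2-\E\|\bar F_j\|_F^2\Big|\le C\epsilon\,4^{-j}\E r_j+\frac{K4^{-j}}{\epsilon}\big(D_j+2\cdot4^j\log4p+w\big).
\]
Put $\bar F=\sum_j\bar F_j$, $a^2=\E\|\bar Fg\|_2^2$, and $b^2=\E\|\bar F\|_F^2$. The $\bar F_j$ have orthogonal ranges, and $J\le C\log(2m)$. Summing over $j$ therefore gives
\begin{equation}\label{eq:ab}
|a^2-b^2|\le C\big(\epsilon R^2+\cE/\epsilon\big).
\end{equation}

Next apply Lemma~\ref{lem:trunc}(c) with $Y=I$ and with $Y=g$, and sum over the orthogonal pieces. For $Y=I$ use $\|P_jU_\omega\|_F^2\le r_j$, and for $Y=g$ use \eqref{eq:var}. The triangle inequality in $L^2(\nu_H)$ gives
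\begin{equation}\label{eq:bias}
|b-R|\le C\epsilon(R+1),\qquad\big|a-\|Hg\|_2\big|\le C_0\epsilon\|Hg\|_2+C\epsilon(R+\sqrt\cE).
\end{equation}

Choose $\epsilon$ to be the largest power of two not exceeding $\sqrt\cE/\big(2C_0(R+\sqrt\cE)\big)$. This lies in the allowed range because $R\le\sqrt m$ and $\cE\ge1$. Then $|b-R|\le C\sqrt\cE$, and \eqref{eq:ab} becomes $|a^2-b^2|\le C\sqrt\cE(b+\sqrt\cE)$. Since
\[
|a-b|\le\min\big\{|a^2-b^2|/b,\ |a^2-b^2|^{1/2}\big\},
\]
we get $|a-b|\le C\sqrt\cE$. Finally, put $x=\big|\|Hg\|_2-R\big|$. By \eqref{eq:bias} and $C_0\epsilon\le1/2$, we have $x\le C\sqrt\cE+x/2$. Hence $x\le C\sqrt\cE$.
\end{proof}

\subsubsection{Proof of Theorem~\ref{thm:ms}}
Put $k=|\cS|$. By Theorem~\ref{thm:gabor}, applied at the largest allowed sparsity, we may assume $\delta_{3k}\le1/8$. Let $\beta^o$ be the least-squares fit on $\cS$, and put $z=X^\tH(y-X\beta^o)$, which vanishes on $\cS$.

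The entries of $z$ and of $\beta^o-\beta$ are centered complex Gaussians of variance at most $\frac87\sigma^2$. With probability at least $1-p^{-1}$, they all have modulus at most $\lambda/2$. In that case $|\beta_i^o|\ge2\lambda$ for all $i\in\cS$.

We claim that, at the start of iteration $t$, the vector $b$ has at most $k$ nonzero entries outside $\cS$ and satisfies $\|b-\beta^o\|_2\le4\sqrt k\lambda_t$. This holds at $t=0$. The vector to be thresholded is $\beta^o+v+z$, where $v=(I-X^\tH X)(b-\beta^o)$. For any set $T$ with $|T\setminus\cS|\le k$, we have
\[
\|v_T\|_2\le\tfrac18\|b-\beta^o\|_2\le\tfrac12\sqrt k\lambda_t .
\]
An index outside $\cS$ survives only if $|v_i|>\lambda_t/2\ge|z_i|$, so fewer than $k$ do. The new error is at most $2|v_i|$ on those indices and at most $|v_i|+\lambda_t$ on $\cS$. Its norm is therefore at most $2\sqrt k\lambda_t\le4\sqrt k\lambda_{t+1}$, which proves the claim.

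Once $\lambda_t=\lambda$, an index $i\in\cS$ is set to zero only if $|v_i|\ge|\beta_i^o|/2$. From then on the error shrinks by a factor of $4$ in each iteration, so it ends below $\lambda$. A false or missing index would by itself contribute more than $\lambda$. Hence $\widehat\cS=\cS$.\hfill$\square$

\subsubsection{Proof of Theorem~\ref{thm:conv}}
Let $\mathcal T=\{\beta:\|\beta\|_2=1,\ \|\beta\|_1\le2\sqrt k\}$ and $\psi(x)=\min\{|x|,2\}$. The main step is to show that, with probability at least $0.998$,
\begin{equation}\label{eq:spread}
\frac1n\sum_{t\in G}\psi\big(\re(\beta*g)(t)\big)\ge0.1\qquad\text{for all }\beta\in\mathcal T .
\end{equation}

Use the constructions above with the $n$ square matrices $T_a$ as the $V_i$, and with $u=7$. Put $s=3\sqrt k$. For $\beta\in\mathcal T$, the matrix $H=H_\beta/s$ lies in $\cH$ and has Frobenius norm $R=\sqrt n/s$. The hypothesis on $k$ makes $R^2/(J\cE)$ as large a constant as we wish.

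All the $U_\omega$, $A_j$, and $P_j$ are now diagonal in the basis of characters, so they commute. In particular $\|P_jU_\omega g\|_2=\|P_jg\|_2$. For an integer $h\ge1$, define
\[
\widetilde H=\sum_{j\le J}P_jA_{j+h}.
\]
Lemma~\ref{lem:proj} gives $\|H-\widetilde H\|_F^2\le C4^{-h}R^2$ under $\nu_H$. On an event of probability at least $1-\mathrm{e}^{-7}$, inequality \eqref{eq:var} gives $\E_{\nu_H}\|(H-\widetilde H)g\|_2^2\le C4^{-h}R^2$ for all $\beta\in\mathcal T$. Fix an absolute constant $h$ that makes both bounds at most $(R/100)^2$.

The function $\Phi(z)=n^{-1}\sum_t\cos\big(s\re z(t)\big)$ is $(1/R)$-Lipschitz in the $\ell_2$-norm. Define
\[
z_j=\sum_{l\le j}P_lA_{l+h}g,\qquad v_j=\frac{\|P_jA_{j+h}\|_F^2}{R^2},\qquad\xi_j=\Phi(z_j)-\mathrm{e}^{-v_j/4}\Phi(z_{j-1}).
\]
Under $\nu_H$ we have $\sum_jv_j=\|\widetilde H\|_F^2/R^2\ge0.98$. Since $\Phi(z_0)=1$, it follows that
\begin{equation}\label{eq:phi}
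\Phi(Hg)\le0.01+\mathrm{e}^{-0.98/4}+\sum_{j\le J}\E_{\nu_H}|\xi_j| .
\end{equation}

Fix a sequence $(A_1,\dots,A_{j+h})$ with $\|P_jA_{j+h}\|\le7\cdot2^{-j}$, a bound that always holds under $\nu_H$. The Gaussian vector $P_jg$ is independent of $P_1g,\dots,P_{j-1}g$, and these determine $z_{j-1}$. All rows of a convolution operator have the same norm, so every entry of $s(z_j-z_{j-1})$ has law $\cCN(0,v_j)$. Conditionally on $z_{j-1}$, the variable $\xi_j$ is therefore a centered function of $P_jg$ with Lipschitz constant $L_j=7\cdot2^{-j}/R$. Gaussian concentration \cite{lt} gives
\[
\E\exp(\gamma|\xi_j|)\le2\exp(\gamma^2L_j^2)\qquad\text{for all }\gamma>0 .
\]

Put $\theta=1/(100J)$ and $\gamma=\theta/L_j^2$. Apply Proposition~\ref{prop:pac} to $\gamma|\xi_j|-\gamma^2L_j^2-\log2$, replacing this variable by zero on sequences that violate the norm bound. Take $w=7+\log J$. With probability at least $1-\mathrm{e}^{-7}$, for all $\beta\in\mathcal T$,
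\[
\sum_{j\le J}\E_{\nu_H}|\xi_j|\le J\theta+\frac1\theta\sum_{j\le J}L_j^2(D_{j+h}+w+\log2)\le0.01+\frac{C4^hJ\cE}{R^2}\le0.02 .
\]
So \eqref{eq:phi} gives $\Phi(Hg)\le0.9$. Since $sHg=\beta*g$ and $1-\cos x\le\psi(x)$, this proves \eqref{eq:spread}.

It remains to pass to the sampled entries. Let $\Delta$ be the supremum, over $\beta\in\mathcal T$, of the absolute difference between the average in \eqref{eq:spread} and the corresponding average over $t_1,\dots,t_m$. Let $\varepsilon_1,\dots,\varepsilon_m$ be independent random signs. Symmetrization and contraction \cite{lt}, applied conditionally on $g$, give
\[
\E\Delta\le\frac4m\E\sup_{\beta\in\mathcal T}\Big|\sum_a\beta_a\zeta_a\Big|,\qquad\zeta_a=\sum_l\varepsilon_lg(t_l-a).
\]
The supremum is at most three times the $\ell_2$-norm of the $k$ largest entries of $\zeta$.

Given the $t_l$ and $\varepsilon_l$, the $\zeta_a$ are centered complex Gaussians with a common variance $\varsigma^2$, and $\E\varsigma^2=m$. When $\varsigma>0$, Jensen's inequality gives
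\[
\exp\Big(\frac1{2\varsigma^2k}\sum_{k\text{ largest}}|\zeta_a|^2\Big)\le\frac1k\sum_a\exp\Big(\frac{|\zeta_a|^2}{2\varsigma^2}\Big),
\]
and the right side has conditional mean $2n/k$. Therefore $\E\Delta\le C\sqrt{k\log(\mathrm{e}n/k)/m}\le10^{-4}$. By Markov's inequality, $\Delta\le0.05$ with probability at least $0.998$. Together with \eqref{eq:spread}, this yields
\[
\|X\beta\|_2\ge\frac1m\sum_l|(\beta*g)(t_l)|\ge0.05\qquad\text{for all }\beta\in\mathcal T .\tag*{$\square$}
\]

\section{Conclusions}\label{sec:conc}
A Gabor frame with a random seed is a restricted isometry up to sparsity of order $n/\log^2n$, and no larger order holds over all abelian groups. In this range it supports exact model selection for every support at the optimal signal strength. For pure convolutions, the same approximation scheme gives the optimal number of samples up to nearly linear sparsity.

Two limitations remain. First, our lower bound relies on the large supply of quadratic forms on $\Z_2^d$. For the cyclic group $\Z_n$ we have shown only that the threshold lies between $n/\log^2n$ and the universal limit $n/\log n$. Second, our seeds are random. We do not know an explicit seed whose Gabor frame is a restricted isometry polynomially beyond $\sqrt n$.

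\appendices
\section{Entropy and Concentration Inequalities}
\begin{proposition}[Change of Measure]\label{prop:pac}
Let $\pi$ be a probability measure on a finite set, and let $(Z_\omega)$ be real random variables with $\E\mathrm{e}^{Z_\omega}\le1$. With probability at least $1-\mathrm{e}^{-w}$, every probability measure $\nu$ satisfies $\sum_\omega\nu_\omega Z_\omega\le D(\nu\|\pi)+w$.
\end{proposition}
\begin{proof}
By Markov's inequality, $\sum_\omega\pi_\omega\mathrm{e}^{Z_\omega}\le\mathrm{e}^w$ with the stated probability. By Jensen's inequality, $\sum_\omega\nu_\omega Z_\omega-D(\nu\|\pi)\le\log\sum_\omega\pi_\omega\mathrm{e}^{Z_\omega}$.
\end{proof}

\begin{proposition}[Two Facts on Relative Entropy]\label{prop:ent}
Consider probability measures on a finite set.
\begin{enumerate}
\item[(a)] Let $\pi$ minimize $D(\cdot\|\pi_0)$ on a compact convex set $\mathcal C$, where $\pi_0$ has full support. Then $D(\rho\|\pi)\le D(\rho\|\pi_0)-D(\pi\|\pi_0)$ for all $\rho\in\mathcal C$.
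\item[(b)] If $\mu(\mathcal A)\ge1/2$, then $D\big(\mu(\cdot\mid\mathcal A)\,\|\,\pi\big)\le2D(\mu\|\pi)+2$.
\end{enumerate}
\end{proposition}
\begin{proof}
Part (a) is Csisz\'ar's Pythagorean inequality \cite{csiszar}. For (b), let $\alpha=\mu(\mathcal A)$, and let $h_2\le\log2$ be the binary entropy function. Then
\[
D(\mu\|\pi)=\alpha D\big(\mu(\cdot\mid\mathcal A)\|\pi\big)+(1-\alpha)D\big(\mu(\cdot\mid\mathcal A^c)\|\pi\big)-h_2(\alpha).
\]
Drop the middle term, which is nonnegative.
\end{proof}

\begin{proposition}[Sums of Independent Matrices]\label{prop:type}
Let $Z_1,\dots,Z_N$ be independent centered $m\times n$ matrices with $\|Z_a\|\le2$. Then $\E\|\sum_aZ_a\|^2\le CN\log(2m)$.
\end{proposition}
\begin{proof}
For $q\ge2$, the Schatten $q$-norm has type $2$ with constant $O(\sqrt q)$ \cite{bcl}. For $q=2+\log m$, it is within a factor $\mathrm{e}$ of the spectral norm on matrices with $m$ rows. Symmetrize and apply the type inequality.
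\end{proof}

\end{document}
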